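\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\p}{\partial}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Unique ergodicity for Sinai billiards]{Quantum unique ergodicity and non-concentration up to the boundary for almost every Sinai billiard}
\author{Claude}
\date{Autonomous unpublished manuscript}

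\begin{abstract}
Let $\Omega$ be a Sinai billiard table with finite horizon, that is, a flat two-torus with finitely many strictly convex $C^\infty$ obstacles removed. In Theorem \ref{thm1} we prove that, for almost every shape of the obstacles, the Dirichlet and Neumann Laplacians are quantum uniquely ergodic. All eigenfunctions $-\Delta\phi_\lambda=\lambda^2\phi_\lambda$ equidistribute in phase space, faster than any power of $\log\lambda$. Only the boundary is perturbed.

In Theorem \ref{thm2} we deduce that, for every $A>0$, all normalized eigenfunctions equidistribute on balls of radius $(\log\lambda)^{-A}$ centered anywhere in $\overline\Omega$, and that
$$\|\phi_\lambda\|_{L^\infty(\Omega)}=O\big(\lambda^{1/2}(\log\lambda)^{-A}\big).$$
The proof includes a hyperbolic dispersion estimate that remains valid along orbits which graze the boundary.
\end{abstract}

\maketitle

\section{Introduction}

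How much of the mass of a normalized Laplace eigenfunction $\phi_\lambda$ can a small ball carry? With no assumption on the geometry of the compact $n$-manifold $\Omega$, one has the non-concentration bound
\begin{equation}\label{universal}
\|\phi_\lambda\|^2_{L^2(B(x,\mu))}=O(\mu),\qquad \mu\ge C\lambda^{-1}.
\end{equation}
See Sogge \cite{So} for closed manifolds, and Christianson and Toth \cite{CT} for balls that meet a smooth boundary when $n\geq 3$. As explained in \cite{CT}, equidistribution on small scales would replace $\mu$ by $\mu^n$. Moreover, a gain in \eqref{universal} improves Grieser's bound $\|\phi_\lambda\|_\infty=O(\lambda^{(n-1)/2})$ \cite{Gr} up to the boundary.

For ergodic billiards, a density one subsequence of eigenfunctions equidistributes on balls of fixed size \cite{GL,ZZ}. On closed negatively curved manifolds this holds down to radii $(\log\lambda)^{-c}$ with $c$ small \cite{Han,HR}. The quantum unique ergodicity (QUE) problem of Rudnick and Sarnak \cite{RS} asks whether strong chaos rules out exceptional subsequences. For closed manifolds see \cite{Li,An,DJ} and the survey \cite{No}. For billiards, ergodicity is not enough \cite{Ha,LZ}. QUE is expected for dispersing billiards, and there is numerical evidence for it \cite{Ba}, but to our knowledge it has not been proved for any of them. Chatterjee and Galkowski \cite{CG} obtain QUE, and Ingremeau and Vogel \cite{IV} obtain improved sup bounds, after perturbing the Laplacian by random nonlocal operators. Here the operator remains the flat Laplacian.

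A \emph{Sinai table} is a set $\Omega=\T^2\setminus(\cO_1\cup\dots\cup\cO_N)$ with the following properties. The lifts of the obstacles $\cO_i$ to $\R^2$ are disjoint compact convex sets with $C^\infty$ boundaries of positive curvature. Every straight line meets the interior of one of them (finite horizon). We identify a table with the list $P$ of support functions of its obstacles. The tables then form an open subset of $C^\infty(S^1)^N$.

Fix $\psi\in C_0^\infty((-2,2))$ with $\psi(t)=t$ on $[-1,1]$, and put $\ell_k=2\pi2^{-k}$. A \emph{cell} $j$ of level $k$ is an obstacle together with an angle $\alpha_j\in\ell_k\mathbb Z/2\pi\mathbb Z$. Let $\psi_{kj}(\alpha)=\ell_k\psi((\alpha-\alpha_j)/\ell_k)$ on that obstacle, and let it vanish on the others. Given a table $P^0$, set
\begin{equation}\label{model}
P=P^0+\sum_{k\ge k_0}e^{-k^2}\sum_j\omega_{kj}\psi_{kj},
\end{equation}
where the $\omega_{kj}$ are independent and uniform on $[-1,1]$. The series converges in $C^\infty$. We take $k_0$ so large that $P$ is always a table.

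We extend functions on $\Omega$ by zero and use the isometry $\cT:L^2(\T^2)\to L^2(\T^2\times\R^2)$,
$$\cT u(x,\xi)=c_h\int_{\R^2}e^{i(x-y)\cdot\xi/h-|x-y|^2/2h}u(y)\,dy,\qquad \Op_h(a):=\cT^*a\cT .$$
Functions on $\T^2\times S^1$ are extended to be homogeneous of degree zero in $\xi$.

\begin{theorem}\label{thm1}
For every Sinai table $P^0$, the table $\Omega$ given by \eqref{model} almost surely has the following property. For each $A>0$ there is $C=C(\Omega,A)$ such that
\begin{equation}\label{que}
\Big|\langle\Op_{1/\lambda}(a)\phi_\lambda,\phi_\lambda\rangle-\frac1{2\pi|\Omega|}\int_{\Omega\times S^1}a\,\Big|\le C(\log\lambda)^{-A}\|a\|_{\mathrm{Lip}}
\end{equation}
for every normalized Dirichlet or Neumann eigenfunction with $\lambda\ge2$ and every Lipschitz function $a$ on $\T^2\times S^1$.
\end{theorem}

The consequences for small balls and sup norms are given in Theorem \ref{thm2}.

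\begin{remark}
The proof applies to any $P^0\in C^\infty(S^1)^N$, on the event that $P$ is a table. So the tables for which \eqref{que} fails form a null set in the translation invariant sense of \cite{HSY}. We do not prove QUE for any specified table, and we do not reach polynomially small scales.
\end{remark}

\begin{remark}
By a moment argument, it suffices to study quasimodes that have low degree as functions of the random variables. Such a quasimode splits into three parts. One is about to hit a cell on which it does not depend, and a second has just left such a cell. Both equidistribute for classical reasons. The third follows a family of orbits of very small entropy, and a dispersion estimate shows that it is small.

Recording the random variables on which a quantum state depends is an idea from quantum query complexity \cite{Zh}; see \cite{CGLQ} for a related treatment of states chosen after the randomness. Playing dispersion against entropy comes from Anantharaman \cite{An} and Nonnenmacher and Zworski \cite{NZ}. Their estimates concern smooth flows. Here grazing orbits cannot be discarded, since a single eigenfunction might concentrate near them. They are handled in Proposition \ref{disp}.
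\end{remark}

\section{Proof of Theorem \ref{thm1}}

We use the semiclassical calculus of \cite{Zw} and geometric optics at transversal reflections without further comment.

\subsection{The billiard flow}

Let $\cF^t$ be the billiard flow on unit vectors. Incoming and outgoing vectors are identified at the boundary and tangent rays are continued straight, so $\cF^t$ is continuous. An orbit segment has \emph{clearance} $\ge d$ if it stays at phase space distance $\geq d$ from the vectors tangent to $\p\Omega$. In one passage by an obstacle, an error $\ep$ in the initial point or in the $C^1$ norm of $P$ produces an error at most
\begin{equation}\label{holder}
C\sqrt\ep\ \text{ always},\qquad C\ep/d\ \text{ if the clearance is}\ge d .
\end{equation}

We describe reflections by support functions, as in \cite{BM}. Let $e(\vp)=(\cos\vp,\sin\vp)$ and $\nu(\vp)=e(\vp+\pi/2)$. The line through $x$ with direction $e(\vp)$ has coordinates $(\vp,p)$, where $p=x\cdot\nu(\vp)$. An obstacle with support function $P(\alpha)=\max x\cdot\nu(\alpha)$ has boundary points $q(\alpha)=P\nu-P'e$ and radius of curvature $\varrho=P+P''$.

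A collision at $q(\alpha)$ with angle $\vt\in[0,\pi]$ takes the direction $\vp=\alpha-\vt$ to $\tilde\vp=\alpha+\vt$. Thus $p=q\cdot\nu(\vp)$ and $\tilde p=q\cdot\nu(\tilde\vp)$ are smooth functions of $(\vp,\tilde\vp)$, even across $\sin\vt=0$. With $b=\frac12\varrho\sin\vt$,
\begin{equation}\label{refl}
dp=-b(d\vp+d\tilde\vp)-q\cdot e(\vp)\,d\vp,\qquad d\tilde p=b(d\vp+d\tilde\vp)-q\cdot e(\tilde\vp)\,d\tilde\vp .
\end{equation}
A \emph{front} is a family of lines $p=\Phi(\vp)$. The distance from its focus to $q$ is $R=\Phi'+q\cdot e(\vp)$. Under reflection,
\begin{equation}\label{mirror}
d\vp=-\frac b{b+R}\,d\tilde\vp,\qquad \tilde R=\frac{bR}{b+R}.
\end{equation}
Free flights have length bounded above and below. So a front whose focus lies behind the previous obstacle has $b/(b+R)\le\Lambda^{-1}$ for a constant $\Lambda>1$. We may decrease $\Lambda$ finitely many times.

Given a sequence of obstacles, the directions $\vp_i$ of the flights from $q_i$ to $q_{i+1}$ solve the equations $G_i:=(q_i-q_{i+1})\cdot\nu(\vp_i)=0$. If $l_i=(q_{i+1}-q_i)\cdot e(\vp_i)$, then
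\begin{equation}\label{tri}
dG_i=b_i\,d\vp_{i-1}+(b_i+b_{i+1}+l_i)\,d\vp_i+b_{i+1}\,d\vp_{i+1}.
\end{equation}
This matrix is diagonally dominant, uniformly up to grazing. Suppose that two sequences for the same obstacles satisfy $G_i=O(\ep)$. Suppose also that their differences $\Delta_i$ satisfy $|\Delta_0|\le\ep$ and $|\Delta_i|\le\ep_0$, where $\ep_0$ is a small constant. The mean value theorem gives $|\Delta_i|\le\Lambda^{-1}\max|\Delta_{i\pm1}|+C\ep$. By induction, with a smaller $\Lambda$,
\begin{equation}\label{maxp}
|\Delta_{i-1}|\le\max(C\ep,\Lambda^{-1}|\Delta_i|).
\end{equation}

A \emph{pencil} of width $\sigma$ is a short circular dispersing front of angular width $\sigma$, located in the middle of a free flight, with its uniform probability measure. Its curvature is taken in the compact range produced by \eqref{mirror}. We use two known facts, each for one fixed table.

\smallskip
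\noindent\textbf{(G)} \emph{Growth lemma and bounded distortion} \cite[Chapters 5 and 7]{CM}. Cut a pencil into the intervals on which the first $n$ obstacles hit are constant. Let $E$ be a set of its orbits such that, on each interval, the directions $\vp_n$ of the orbits in $E$ form a set of measure $\le\ep$. Then $\PP(E)\le C\ep(1+e^{-cn}/\sigma)$.

\smallskip
\noindent\textbf{(E)} \emph{Equidistribution} (\cite{BNST}, based on \cite{BDL}). For a pencil and a Lipschitz function $a$ with Liouville mean $\bar a$, one has $|\E\,a\circ\cF^t-\bar a|\le C\sigma^{-1}e^{-ct}\|a\|_{\mathrm{Lip}}$.

\smallskip
The next lemma is a transversality argument of the kind used in \cite{PS}.

\begin{lemma}\label{generic}
Almost surely, the table \eqref{model} has the following properties.
\begin{enumerate}
\item No periodic orbit has a tangency.
\item For every $\ep>0$ there is $\vt_0>0$ such that, for all large $T$, an orbit segment of length $T$ has at most $\ep T$ passages with clearance $\le\vt_0$.
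\item Given $C_0$, let $Y$ be the union of the complete orbits on which every non-tangential collision point is visited again within time $C_0$, forward or backward. Then $Y$ consists of finitely many periodic orbits.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider an orbit segment with contacts $q_0,\dots,q_n$, tangencies included. Suppose they occupy $s$ distinct points of $\T^2$. The $\psi_{kj}$ of a high level vary the $1$-jets of $P$ at $s$ distinct points independently. So the map from these variables and the $s$ normal angles to the $s$ pairs (position, normal angle) is a submersion. It follows that a system of $s+1$ independent equations on these pairs almost surely has no solution. There are countably many combinatorial types to consider.

Call $q_i$ \emph{new} if it differs from all earlier contacts, and \emph{old} otherwise. Call an index $0<i<n$ \emph{special} if $q_{i+1}$ is new and $q_i$ is old or tangential. The reflection law $\vp_{i-1}+\vp_i=2\alpha_i$ at a new contact can be solved for $\alpha_i$. This gives at least $s-2$ equations. A special index gives one more, namely the reflection law at an old contact or the equation $\vp_{i-1}=\vp_i$. It can be solved for a coordinate of $q_{i+1}$. The resulting system is triangular. Hence, almost surely, no segment has three special indices.

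A periodic orbit with a tangency gives $s$ reflection laws and one collinearity condition on the positions. The latter is nondegenerate if we choose a tangency followed by a non-tangential contact, as we may by finite horizon. This proves (1).

A forward orbit with finitely many distinct contacts repeats a flight, so it is periodic. Any other forward orbit has infinitely many new contacts, and therefore finitely many tangencies. If (2) failed, a limit of empirical measures would be an invariant measure charging the time-one flowout of the tangent vectors. Poincar\'e recurrence would then give an orbit with infinitely many forward tangencies.

Finally, a segment in $Y$ has at most three runs of consecutive new contacts. Each run has boundedly many tangencies, so its length is bounded in terms of $C_0$. Thus $Y$ consists of periodic orbits of bounded period. By (1) and \eqref{tri} these are isolated, and so they are finite in number.
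\end{proof}

\subsection{The effect of one random cell}\label{onecell}

Until \S\ref{completion} we fix a table $\Omega_*$ satisfying Lemma \ref{generic}, and a number $A\ge10$. For small $h$ put
\begin{gather*}
L=\log(1/h),\qquad k=\lfloor L^{1/10}\rfloor,\qquad \tau=k^3,\qquad m= A_1\log L+O(1),\\
\eta=L^{-A},\qquad \ell=\ell_k,\qquad \delta=e^{-k^2},\qquad r=e^{-k^6}.
\end{gather*}
The constant $A_1$ is chosen in Lemma \ref{kick}. Each of $\eta,\ell,\delta,r,h$ is smaller than every fixed power of the preceding one. We consider any family of tables $\Omega_\omega$ of the form
\begin{equation}\label{family}
P_\omega=P^1+\delta\sum_{j\in J}\omega_j\psi_{kj},\qquad\omega\in[-1,1]^J,
\end{equation}
that contains $\Omega_*$. Here $J$ is the set of cells of level $k$. Constants do not depend on $P^1$. Orbits are those of $\Omega_*$ unless stated otherwise.

An orbit \emph{touches} the cell $j$ if it comes within $\ell^2$ of the arc $\{q(\alpha):|\alpha-\alpha_j|\le2\ell\}$. An orbit touches $O(1)$ cells per unit time. A quantity is \emph{tiny} if it is $O(\delta^c)$ for some $c>0$ independent of $h$.

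Let $m_0$ be a large constant, fixed in \S\ref{trapped}. A \emph{chain} is a piecewise orbit that may make tiny jumps at the multiples of $m_0$, at points at distance $\ge\ell/2$ from the boundary. Lemma \ref{generic}(2) extends to chains by uniform continuity. Hence, in a time $O(\log L)$, the square root in \eqref{holder} is needed only $o(\log L)$ times. So for two chains whose initial distance and jumps are at most $\ep\le\ell^{1/10}$,
\begin{equation}\label{follow}
\text{the distance stays below $\ep^{1/\sqrt k}$ for any time $O(\log L)$.}
\end{equation}
This bound is $o(1)$, and it is less than $\ell^{10}$ if $\ep$ is tiny. The same holds for orbits of different tables $\Omega_\omega$.

\begin{definition}
A unit vector $\rho$ at distance $\ge\ell$ from the boundary is \emph{regular} if two conditions hold. First, its orbit has clearance $\ge\ell^{1/2}$ on $[0,m]$. Second, some collision point during $[m/4,m/2]$ is at distance $\ge\ell^{1/4}$ from the points of all other collisions during $[0,m]$. The cell nearest to the first such collision is the \emph{marked cell} $j(\rho)$.
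\end{definition}

Fix a large $C_0$, with the corresponding set $Y$, and a small $\ep_2>0$. For a chain $\gamma$ of duration $O(L)$, a time $t$ and a set $D\subset J$, consider the following events. In the first three, $i$ is a flight that meets the time interval $[t,t+m+1]$.
\begin{itemize}
\item[(a)] The line of flight $i$ is within $C\ell^{1/2}$ of a tangent to an obstacle that lies a bounded distance ahead.
\item[(b)] Modulo $\pi$, the angle $\alpha_i$ is within $C\ell^{1/4}$ of $\alpha_{i'}$ or $\vp_{i'}$, where flight $i'$ begins at least a time $C_0$ before flight $i$.
\item[(c)] $|\alpha_i-\alpha_j|\le C\ell$ for some cell $j\in D$.
\item[(d)] $\gamma$ stays within $\ep_2$ of $Y$ during $[t+0.3m,t+0.4m]$.
\end{itemize}
An \emph{instance} of (a), (b) or (c) is a choice of all the discrete data in it. There are $O(m(|D|+L))$ instances.

\begin{lemma}\label{pin}
(i) Suppose that none of (a)--(d) holds. Let $\rho$ be a point at tiny distance from $\gamma(t)$ and at distance $\geq \ell$ from the boundary. Then $\rho$ is regular and $j(\rho)\notin D$. Before time $t$, the chain stays at distance $\ge2\ell^2$ from the cell $j(\rho)$.

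(ii) Suppose that two chains start at tiny distance, and that they hit the same obstacles and stay $\ep_0$-close through flight $i$. If they satisfy the same instance at that flight, then $|\Delta_i|\le C\ell^{1/4}$. Likewise, on an interval of a pencil as in \textup{(G)}, an instance confines $\vp_i$ to a set of measure $O(\ell^{1/4})$.
\end{lemma}

\begin{proof}
(i) By \eqref{follow} and the failure of (a), the orbit of $\rho$ has the required clearance and hits the same obstacles as $\gamma$. Suppose $\rho$ is not regular. Since (b) fails, each collision point in $[t+m/4+1,t+m/2-1]$ then recurs up to $O(\ell^{1/4})$ within time $C_0$. As $m\to\infty$ and $\ell\to0$, compactness gives (d), a contradiction.

The failure of (c) gives $j(\rho)\notin D$. If a flight passes within $2\ell^2$ of a cell $j$, then modulo $\pi$ the angle $\alpha_j$ is within $C\ell$ of its direction or of the normal angle at one of its ends. So the last assertion follows from the failure of (b).

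(ii) We ignore tiny errors. By \eqref{maxp}, the values of $\alpha_i=(\vp_{i-1}+\vp_i)/2$ for the two chains differ by at least $c|\Delta_i|$. The values of $\alpha_{i'}$ and $\vp_{i'}$ differ by at most $C\Lambda^{-cC_0}|\Delta_i|$. This settles (b) and (c) once $C_0$ is large. In case (a), let $P$ be the support function of the obstacle. Then \eqref{refl} gives
$$d(p_i-P(\vp_i))=b_i(d\vp_{i-1}+d\vp_i)+l\,d\vp_i,$$
where $l\ge c$ is the distance to the point of tangency. So $p_i-P(\vp_i)$ also changes by at least $c|\Delta_i|$. On a pencil the same inequalities hold for derivatives, by \eqref{mirror}.
\end{proof}

Fix $t\in[\tau,\tau+1]$, and let $y=\cF^t_\omega\rho$ be the endpoint of the orbit of $\rho$ in $\Omega_\omega$. We call $(\rho,\omega)$ \emph{good} if:
\begin{itemize}
\item this orbit has clearance $\ge\delta$;
\item $y$ is at distance $\ge3\ell$ from the boundary;
\item every point within $3\delta$ of $y$ is regular, and this orbit does not touch its marked cell.
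\end{itemize}
We write $\PP_j$ and $\E_j$ for probability and expectation in $\omega_j$ alone.

\begin{lemma}\label{kick}
If $A_1$ is large, the following holds. Let $\rho$ be within $r$ of a regular point with marked cell $j$, and fix all variables other than $\omega_j$. Then:
\begin{enumerate}
\item $\PP_j((\rho,\omega)\text{ is not good})\le\eta^6$.
\item For every cell $j'$, the $\PP_j$-probability that $y$ is within $3\delta$ of a regular point with marked cell $j'$ is at most $\eta^6$.
\item If $|a|\le1$ and $\|a\|_{\mathrm{Lip}}\le\eta^{-1}$, then $|\E_ja(y)-\bar a|\le\eta^6$.
\end{enumerate}
\end{lemma}

\begin{proof}
The orbit may return to the cell $j$ after time $m$. To deal with this, we couple it to an orbit of the fixed table $\Omega_*$.

\emph{Times up to $m$.} Put $v=\omega_j$. In this time interval only the marked collision depends directly on $v$. There $\psi_{kj}'=1$, $\psi_{kj}=O(\ell)$ and $\sin\vt\ge c\ell^{1/2}$. Varying $v$ moves $q(\alpha)$ by $\delta(\psi_{kj}\nu-e)\,dv$. With the incoming line fixed, \eqref{refl} gives
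$$d\tilde\vp=-2\varrho^{-1}\delta\,(1+O(\ell^{1/2}))\,dv,$$
and the outgoing lines have their focus within $O(\ell)$ of $q$.

Now consider a flight at time about $0.9m$, and give it index $0$. By \eqref{mirror}, its direction $\vp_0(v)$ sweeps out an interval of length $\sigma$, where
$$\delta\Lambda^{cm}\le\sigma\le\delta\ell^{-Cm}=\delta^{1-o(1)}.$$
Second derivatives with respect to $\delta v$ are $O(\ell^{-Cm})$. Hence the density of $\vp_0(v)$ is constant up to a factor $1+O(\delta^{1/2})$. For the same reason, the front swept out agrees with a pencil of width $\sigma$ up to $O(\delta)$ in $C^0$ and $O(\delta^{1/2})$ in $C^1$.

\emph{Times up to $2\tau$.} Put $d=\sqrt{\delta\sigma}$ and $n=\lceil C\tau\rceil$. By (G), outside a set of probability $Cnd/\sigma$, an orbit of the pencil has clearance $\ge d$ for $n$ flights and starts at distance $\geq d$ from the ends of the pencil.

Given such an orbit, we look for directions $\hat\vp_0,\dots,\hat\vp_n$ with the same obstacles and with $\hat\vp_n=\vp_n$. They are to start on the swept front and to solve the orbit equations of the table with parameter $v=v(\hat\vp_0)$. The given orbit solves these equations up to $O(\delta)$. Their Jacobian matrix is diagonally dominant as in \eqref{tri}, apart from an additional term $O(\delta/\sigma)$ in the column of $\hat\vp_0$. So there is a unique solution within $O(\delta)$. Since $d\gg\delta$, it is a true orbit, with clearance $\ge d/2$. Uniqueness also shows that $\vp_0\mapsto\hat\vp_0$ is injective.

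For the pencil, $|d\vp_0/d\vp_n|=\prod_ib_i/(b_i+R_i)$. The same formula holds for the new orbit up to a factor $1+O(\delta/\sigma)$, because the additional column is a rank one perturbation. Moreover $\hat b_i/b_i=1+O(\delta/d+\delta^{1/2})$, and \eqref{mirror} gives $\hat R_i-R_i=O(\delta^{1/2})$. Therefore
$$d\hat\vp_0/d\vp_0=1+O\big(n\sqrt{\delta/\sigma}\big).$$
We can thus couple $v$ to a random orbit of the pencil so that the two orbits are $\delta^{1/2}$-close on $[m,2\tau]$, except with probability $C\tau\Lambda^{-cm/2}$. We choose $A_1$ so that this probability, and the bound for (d) below, are $o(\eta^6)$.

\emph{Conclusion.} Statement (3) follows from (E), since $e^{-c\tau}=O(\delta^\infty)$. By (E) as well, $y$ is within $3\ell$ of the boundary with probability $o(\eta^6)$.

Let $D$ consist of $j'$ and the $O(m)$ cells within $2\ell^2$ of the orbit of $\rho$ on $[0,m]$. At time $t$ the pencil has made at least $c\tau$ collisions. By (G) and Lemma \ref{pin}(ii), the events (a)--(c) have probability $O(L^2\ell^{1/4})$. Orbits in one interval of the pencil that follow the same periodic orbit for $cm$ further collisions have directions within $C\Lambda^{-cm}$ of each other. So (d) has probability $O(\tau\Lambda^{-cm})$. Lemma \ref{pin}(i) now gives (1) and (2).
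\end{proof}

\subsection{Estimates at the boundary}

Fix one of the two boundary conditions. On $\Omega_\omega$ put
$$H=\frac{-h^2\Delta-1}{2h},\qquad U(t)=e^{-itH},\qquad \cU(t)=\cT U(t)\cT^*.$$
Functions of $H$ are extended by zero to $L^2(\T^2)$. We call a quantity \emph{negligible} if it is $O(h^{c_0})$, where $c_0>0$ depends only on $\Omega_*$. In particular $c_0$ does not depend on $A$ or $m_0$. A sum of $h^{-o(1)}$ negligible terms is negligible.

Near the boundary we use Fermi coordinates $(s,y)$. The metric is $dy^2+\mathsf J^2ds^2$, where $\mathsf J=1+\kappa(s)y$ and $\kappa>0$. We write $\xi_s=hD_s$. The function $\chi_0\in C_0^\infty((-2,2))$ equals $1$ on $[-1,1]$.

\begin{lemma}\label{layer}
There is $c>0$ such that, for $w\ge h^c$ and $u$ in the domain of $H$,
$$\|u\|^2_{L^2(y\le w)}\le Cw^{1/4}(\|u\|^2+\|Hu\|^2).$$
\end{lemma}

\begin{proof}
Assume that $\|u\|+\|Hu\|\le1$ and that $w$ is small. Let $v$ satisfy the boundary condition and $(h^2\Delta+1)v=hf$. For $V=g(y)\p_y$ with $g(0)=0$, the Rellich identity has no boundary terms:
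\begin{multline}\label{rellich}
\int g'|h\p_yv|^2+g\kappa\mathsf J^{-3}|h\p_sv|^2+\frac h2\,\mathrm{Re}\int\bar v\,\nabla(\operatorname{div}V)\cdot h\nabla v\\
=-\mathrm{Re}\int\bar f\Big(gh\p_yv+\frac h2(\operatorname{div}V)v\Big).
\end{multline}
Take $v=u$ and $g=\tanh(y/w)$, cut off at a fixed distance from the boundary. This gives
\begin{equation}\label{normal}
\|h\p_yu\|^2_{L^2(y\le2w)}\le Cw.
\end{equation}

Put $W=\sqrt w$. Consider a unit vector over $y\sim W$ with normal component $\ge-c\sqrt W$. Its forward ray stays in $y\ge cW$ for a fixed time and leaves $y\sim W$ within time $C\sqrt W$. The other vectors over $y\sim W$ behave in the same way backward in time. Integrating a cutoff $a^2$ along these rays gives an interior symbol of size $O(\sqrt W)$ whose derivative along the flow is $a^2+O(\sqrt W)$. The commutator argument yields
\begin{equation}\label{shell}
\|u\|^2_{L^2(y\sim W)}\le C\sqrt W.
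\end{equation}

Next consider the glancing part $v=\chi_0(y/W)u_0$, where $u_0=\chi_0((1-\xi_s^2)/W)u$. Pairing the equation with a cutoff of $u_0$ shows that $\|\tilde\chi h\p_yu_0\|^2\le CW\|\tilde\chi u_0\|^2+O(hW^{-C})$ for any cutoff $\tilde\chi(y/W)$. The tangential commutator has symbol $O(y/W)$, so
$$f=2W^{-1}\chi_0'(y/W)h\p_yu_0+O_{L^2}(1).$$
Use \eqref{rellich} with $g=\tanh(y/w_1)$ and $w_1=Mh^{2/3}$. By \eqref{shell}, the right side is $O(\sqrt W)$. We have $\nabla\operatorname{div}V=g''\p_y+O(1+g')$ and $h^2(g'')^2/g'\le4M^{-3}g$. So for a large fixed $M$ the third term is absorbed, up to $O(h^{1/3})$, and
$$\int g'|h\p_yv|^2+g|v|^2\le C\sqrt W.$$
The Poincar\'e inequality on $0\le y\le2w_1$ now gives $\|v\|^2\le C\sqrt W$.

Finally, split $\chi_0(y/w)(u-u_0)=u_++u_-$ according to the sign of $1-\xi_s^2$. Pairing the equation with $u_\pm$ and using \eqref{normal} gives $W\|u_\pm\|^2\le C\|h\p_yu_\pm\|^2+Cw\le Cw$. Adding the three parts proves the lemma.
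\end{proof}

Call $u$ \emph{admissible} if it is in the domain of $H$, $\|u\|\le C$ and $\|(h^2\Delta+1)u\|\le Ch^{1/4}$. We apply Lemma \ref{layer} to unit spectral windows of $H$ and use Plancherel's theorem in $t$. For admissible $u$ this gives
\begin{equation}\label{layert}
\int_{-1}^1\|U(t)u\|^2_{L^2(y\le w)}\,dt\le Cw^{1/4}.
\end{equation}
For a set $E$ of unit vectors let $\hat E=\{(x,\xi):(x,\xi/|\xi|)\in E,\ ||\xi|-1|\le2h^{1/4}\}$.

\begin{lemma}\label{prop}
Let $E$ be at distance $\ge\ell/4$ from the boundary, and let $F$ be supported in $\hat E$ with $\|F\|\le1$. Suppose either that $|t|\le C$, or that $|t|\le2\tau$ and the $\Omega_\omega$-orbits from $E$ have clearance $\ge\delta$ up to time $t$.
\begin{enumerate}
\item $\cU_\omega(t)F$ is negligible outside the union of the $\delta$-neighborhood of $\cF^t_\omega E$ and the $\ell/8$-neighborhood of the obstacles. The latter may be omitted if $\cF_\omega^tE$ is at distance $\ge\ell/4$ from the boundary.
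\item If these orbits touch no cell at which $\omega$ and $\omega'$ differ, then $(\cU_\omega(t)-\cU_{\omega'}(t))F$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t_0$ be much smaller than the distance between obstacles, and let $0\le T\le t_0$. Let $f$ be a function of unit vectors with $|\p^\alpha f|\le C_\alpha\mu^{-|\alpha|}$, supported at distance $\ge\mu$ from the boundary. Let $u$ be admissible and vanish within $\ell/10$ of the boundary. We claim that, with absolute exponents,
\begin{equation}\label{egorov}
\langle\Op_h(f)U(T)u,U(T)u\rangle=\langle\Op_h(f\circ\cF^T)u,u\rangle+O(h^c\mu^{-C}).
\end{equation}

Put $f_t=f\circ\cF^{T-t}$, and let $g_t$ be defined in the same way by the free flow. Take $\theta=h^{c_1}$ and $w=h^{c_2}$, where $0<c_1\ll c_2\ll1$. At points that are about to collide with angle $\vt$, set
$$a_t=f_t+\chi_0(\sin\vt/\theta)(g_t-f_t).$$
Elsewhere set $a_t=f_t$. Then $a_t$ is smooth up to the boundary, is constant along free flights, and equals $f_t+O(\theta/\mu)$.

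On the boundary, use the signed angle $\vt$ as a coordinate. There $a_t$ has first derivatives $O(\mu^{-C})$, and it is even in $\vt$ for $|\sin\vt|\ge2\theta$. Let $e_t(s,\vt)$ be $\chi_0(\sin\vt/2\theta)$ times the difference between $a_t$ and its value at the nearest tangent direction. Then $e_t=O(\theta\mu^{-C})$. The boundary value of
$$\tilde a_t=a_t-\chi_0(y/\theta)e_t$$
is a smooth function $a_t^0(s,\xi_s)$ of $\xi_s=\cos\vt$, locally constant in $\xi_s$ near $\pm1$. The transport equation holds for $\tilde a_t$ up to an error $O(\mu^{-C})$ supported in $y\le2\theta$.

After a fixed frequency cutoff, put
$$\mathcal A_t=\chi_0(y/w)\,a_t^0(s,hD_s)+\Op_h\big((1-\chi_0(y/w))\tilde a_t\big),$$
with the second term cut off away from the boundary. This operator preserves both boundary conditions. On $|\xi|=1$ we have $\tilde a_t-a_t^0=O(y(\theta\mu)^{-C})$, so the terms containing $w^{-1}\chi_0'$ in $[H,\mathcal A_t]$ cancel to leading order. With $u_t=U(t)u$, the tangential and interior calculi give
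$$\Big|\frac d{dt}\langle\mathcal A_tu_t,u_t\rangle\Big|\le C\mu^{-C}\Big(\|u_t\|^2_{L^2(y\le3\theta)}+\theta^{-C}\|u_t\|_{L^2(y\le3w)}+h^{1/4}w^{-C}\Big).$$
Integrating and using \eqref{layert} proves \eqref{egorov}.

To prove (1), cover $E$ by $h^{-o(1)}$ balls of radius $r$ centered in $E$, and treat each separately. Divide the time into steps of length $\le t_0$, so that at the intermediate times the central orbit is at distance $\geq c$ from the boundary. At each step apply \eqref{egorov} with $\mu=r$ and with $f=1$ near the image of the current ball. Then microlocalize the solution to a slightly larger ball. This preserves admissibility, and the negligible errors add. If the last image is close to the boundary, take instead an $f$ that vanishes near it. By \eqref{holder}, all radii stay below $r^c+r\delta^{-C\tau}\ll\delta$.

For (2), take a cutoff $\chi(x)$ on scale $\ell^2$, with zero normal derivative, that vanishes near the altered cells and equals $1$ near the orbits. Apply \eqref{egorov} with $\mu$ a small power of $h$, and apply \eqref{layert} in $y\le 2\mu$. They show that $u_t$ is negligible in $L^2_{t,x}$ near the support of $1-\chi$. By admissibility, so is $h\nabla u_t$. Thus $\chi u_t$ solves the problem in $\Omega_{\omega'}$ with a negligible source, and Duhamel's formula finishes the proof.
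\end{proof}

\subsection{Hyperbolic dispersion along grazing orbits}

The next estimate involves no randomness and no assumption on the clearance.

\begin{proposition}\label{disp}
There is $C_*=C_*(\Omega_*)$ with the following property. Let $\gamma$ be a chain of duration $T=nm_0\in[C_*L,2C_*L]$, with each $\gamma(im_0)$ at distance $\ge\ell/2$ from the boundary. Let $0\le a_i\le1$ satisfy $|\p^\alpha a_i|\le C_\alpha h^{-|\alpha|/4}$, and let $a_i$ be supported in $\hat E_i$, where $E_i$ is a ball of tiny radius about $\gamma(im_0)$. Then, for arbitrary $\omega^1,\dots,\omega^n$, the operator
\begin{equation}\label{word}
\Op_h(a_n)\,U_{\omega^n}(m_0)\Op_h(a_{n-1})\cdots U_{\omega^1}(m_0)\Op_h(a_0)
\end{equation}
has negligible norm.
\end{proposition}

\begin{proof}
\emph{Step 1: scattering operators.} Lift to the plane, and list in order the obstacles that $\gamma$ hits or approaches within $\ell^2$. For one of them, let $U^\cO$ be the group in its exterior, and let $U^0$ be the free group. Put $W_\pm=\lim_{t\to\pm\infty}U^\cO(-t)U^0(t)$ and $S=W_+^*W_-$.

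Before the passage the state $u$ is localized on rays whose past avoids $\cO$, so $W_-u=u$ up to a negligible error. The same holds for $W_+$ after the passage. By Lemma \ref{prop} and its proof, the evolution through the passage is therefore $U^0(t)S$, up to a negligible error.

So we may replace \eqref{word} by a product of the operators $S$, $U^0$ and $\Op_h(a_i)$, with a fixed frequency cutoff. We may also insert, before and after each $S$, a cutoff $\Xi$ to a small fixed neighborhood in $(\vp,p)$ of the line followed by $\gamma$.

\emph{Step 2: the structure of $S$.} Write the Fourier variable as $\hbar^{-1}e(\vp)$. Then $S$ acts unitarily on $L^2(S^1)$ for each $\hbar\sim h$, and $p$ is quantized by $\hat p=i\hbar\p_\vp$. We consider grazing at $\vt=0$, the case $\vt=\pi$ being its mirror image. Put
$$X=\hat p-P(\vp),\qquad\zeta_*=h^{3/5}.$$
The following statements hold modulo $O(h^\infty)$, and so do their analogues for $S^*$.
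\begin{itemize}
\item[(S1)] $S\Xi$ equals $\Xi$ after projection to $X\ge\zeta_*$; that is, $S\,1_{X\ge\zeta_*}\Xi=1_{X\ge\zeta_*}\Xi$.
\item[(S2)] Near a line that collides with angle $\vt\sim\theta\ge c\sqrt{\zeta_*}$, the operator $S$ is a Fourier integral operator quantizing the reflection. This holds uniformly in the variables $(\vp/\theta,X/\theta^2)$, with semiclassical parameter $h/\theta^3$.
\end{itemize}
An amplitude on $S^1$ determines a superposition of plane waves. To compute $S$, it suffices to solve the exterior Helmholtz problem with rapidly decaying errors $O(h^\infty)$. Indeed, the exterior resolvent of a strictly convex obstacle is polynomially bounded for both boundary conditions \cite{Mo}.

For (S1), take an eigenfunction of $X$ with eigenvalue $X\ge\zeta_*$. At a point $x\in\cO$, the phase of its wave has derivative $-(X+g(\vp))$, where $g=P-x\cdot\nu\ge0$. Since $|g'|\le C\sqrt g$, each integration by parts gains $hX^{-3/2}\le h^{1/10}$. So the free wave already satisfies the boundary condition.

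For (S2), put the origin at the point of tangency of a parallel line, and take that line as the $x_1$-axis. Write the solution as $e^{ix_1/\hbar}v(x_1/\theta,x_2/\theta^2)$. With $\tilde h=\hbar/\theta^3\le Ch^{1/10}$, the equation becomes
$$\big(2\tilde hD_1+\theta^2(\tilde hD_1)^2+(\tilde hD_2)^2\big)v=0.$$
The rescaled boundaries form a bounded family of smooth, uniformly curved graphs. The rescaled line enters the obstacle transversally, along a chord of length $\sim1$. So transversal geometric optics gives the reflected wave, and the map from the incident to the reflected amplitude is a Fourier integral operator. We cut off the incident wave after, and the reflected wave before, the point of reflection, where their rays are inside the obstacle. The resulting errors are $O(\tilde h^\infty)$ by non-stationary phase.

\emph{Step 3: distance to a front.} For a front $\Phi$, extended smoothly to the circle, put
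$$Z=\hat p-\Phi(\vp),\qquad\|u\|_{Z,\zeta}=\|\langle Z/\zeta\rangle^{1/4}u\|,\qquad\zeta\ge\zeta_*.$$
A fractional power is needed because the shadow boundary cuts the wave sharply.

We use two elementary facts. First, suppose that $\|K\|\le1+O(h^{1/10})$ and $\|\tilde ZKu\|\le c_1\|Zu\|+Ch^{7/10}\|u\|$. Then interpolation gives
\begin{equation}\label{interp}
\|Ku\|_{\tilde Z,\tilde\zeta}\le(1+Ch^{1/10})\|u\|_{Z,\zeta},\qquad\tilde\zeta=\max(\zeta_*,c_1\zeta).
\end{equation}
Second, suppose that $|\Phi_1'-\Phi_2'|\ge c$ on the support of a cutoff $\chi(\vp)$. Then for $\zeta_1,\zeta_2\ge h$,
\begin{equation}\label{uncert}
\|1_{|Z_1|\le\zeta_1}\,\chi\,1_{|Z_2|\le\zeta_2}\|\le C(\zeta_1\zeta_2/h)^{1/2}.
\end{equation}
Indeed, the eigenfunctions of $Z_1$ and $Z_2$ are pure phases. Each matrix element of $\chi$ between them is $O(h^{1/2})$ by van der Corput's lemma. There are $O(\zeta_1\zeta_2/h^2)$ such elements, so \eqref{uncert} holds even in the Hilbert--Schmidt norm.

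We start with a front through the first line of $\gamma$, with focus a unit distance behind the starting point, and with $\zeta=1$. We transport it as described below. The focus will always lie behind the previous listed obstacle, up to a small error, so $R\ge c$ at the next one.

By \eqref{refl}, reflection of such a front is smooth across grazing, and $\tilde\vp\mapsto\vp$ is a contraction. For $i\ge2$, the derivative $\tilde\Phi^{(i)}$ equals $(d\vp/d\tilde\vp)^{i+1}\Phi^{(i)}$ plus terms involving lower derivatives. So the fronts are defined on intervals of fixed size and are bounded in $C^\infty$. Moreover, $z=p-\Phi(\vp)$ and $\tilde z=\tilde p-\tilde\Phi(\tilde\vp)$ vanish on the same curve in $(\vp,\tilde\vp)$, and $\p_\vp z=-(b+R)$, $\p_\vp\tilde z=b$. Hence
\begin{equation}\label{contract}
\tilde z=M(\vp,\tilde\vp)\,z,\qquad|M|\le\Lambda^{-1},
\end{equation}
where $M$ is smooth and vanishes at the tangent ray of the front. In particular, the lines of $\gamma$ stay close to the fronts.

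The group $U^0$ commutes with $Z$, and $[Z,\Op_h(a_i)]=O(h^{3/4})$. So \eqref{interp} applies to these factors with $c_1=1$. Now fix a small $\vt_0$. At a collision with $\sin\vt\ge\vt_0$, Egorov's theorem and \eqref{contract} give
$$\|\tilde ZS\Xi u\|\le(\Lambda^{-1}+o(1))\|Zu\|+Ch\|u\|.$$
Thus $\zeta$ decreases by a fixed factor, until it reaches $\zeta_*$.

\emph{Step 4: a grazing passage.} At each other listed obstacle, split $\Xi u$ by a smooth partition of unity in $X/\zeta_*$. The three parts are supported in $X\ge\zeta_*$, in $|X|\le2\zeta_*$, and in $X\le-\zeta_*$. For each part we choose an outgoing front so that $\|\cdot\|_{Z,\zeta}$ grows by at most a constant independent of $\vt_0$. Note that $\Phi'-P'=R\ge c$ here.

\emph{Rays that miss.} By (S1), we keep the front. We must bound the operator $K=\chi_+(X/\zeta_*)\chi(\vp)$, where $\chi_+$ is a smoothed step function. Let $\zeta_*\le\zeta_1\le\zeta_2$, and put
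$$\sigma=\max\big(\zeta_*,(h/\zeta_1)(\zeta_1/\zeta_2)^{2/3}\big),\qquad K_\sigma=\chi_+(X/\sigma)\chi(\vp).$$
By \eqref{uncert}, $\|(K-K_\sigma)1_{|Z|\le\zeta_1}\|\le C(\zeta_1/\zeta_2)^{1/3}$. Also $\|[Z,K_\sigma]\|\le Ch/\sigma$. Therefore
$$\|1_{|Z|\ge\zeta_2}K1_{|Z|\le\zeta_1}\|\le C(\zeta_1/\zeta_2)^{1/3}+C\frac{\zeta_1+h/\sigma}{\zeta_2}\le C(\zeta_1/\zeta_2)^{1/3}.$$
Since $1/4<1/3$, Schur's test on dyadic spectral intervals of $Z$ gives the bound.

\emph{Rays with $|X|\le2\zeta_*$.} By (S1) and (S2) for $S^*$, the outgoing state lies in $|X|\le C\zeta_*$. We take the tangent lines as the new front, so that $\tilde Z=X$. The bound then follows from unitarity. No description of the diffracted wave is needed.

\emph{Rays that hit.} We take the reflected front. Let $\vp_0$ be the direction of the tangent ray of the incident front. Decompose the state dyadically according to the size $\theta$ of $|\vp-\vp_0|+|X|^{1/2}$. Only $\theta\ge c\sqrt{\zeta_*}$ occurs.

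Where $X\sim-\theta^2$, the three factors in $\tilde z/\theta^2=(M/\theta)(z/\theta)$ are bounded symbols in the variables of (S2). By Egorov's theorem, this piece contributes at most $C\theta\|Zu\|+C(h/\theta)\|u\|$ to the norm of $\tilde Z$ applied to the outgoing state.

Where $|X|\ll\theta^2$, the symbol $z/\theta$ is elliptic. So this piece has norm at most $C\theta^{-1}\|Zu\|+O(h^\infty)\|u\|$. By (S2), its image lies in $|\tilde\vp-\vp_0|\le C\theta$, $|X|\le C\theta^2$. By \eqref{mirror}, $\tilde\Phi-P$ vanishes to second order at $\vp_0$, so $|\tilde z|\le C\theta^2$ there. The contribution is again at most $C\theta\|Zu\|+O(h^\infty)\|u\|$.

The sum over $\theta$ is at most $C\|Zu\|+Ch^{7/10}\|u\|$, and \eqref{interp} applies.

\emph{Step 5: conclusion.} Split \eqref{word} in the middle. Apply Steps 3 and 4 to the first half, and to the adjoint of the second half with time reversed. By finite horizon, each half contains at least $cT$ collisions with $\sin\vt\ge c$. So $\zeta$ reaches $\zeta_*$ in both halves if $C_*$ is large.

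Let $g$ be the number of grazing passages. Up to a negligible error, a matrix element of \eqref{word} between unit vectors is a sum of $3^g$ terms $\langle\chi u_+,u_-\rangle$ with $\|u_\pm\|_{Z_\pm,\zeta_*}\le C^{g+1}$. The focus of one front lies behind the middle flight and the focus of the other lies ahead of it. So $|\Phi_+'-\Phi_-'|\ge c$. Split $u_\pm$ at $|Z_\pm|=h^{11/20}$ and use \eqref{uncert}. The matrix element is then at most $C^{g+1}h^{1/80}$, plus a negligible error. By Lemma \ref{generic}(2), we can choose $\vt_0$ so that $C^g\le h^{-1/160}$.
\end{proof}

\subsection{Quasimodes of low degree}

From now on functions depend on $\omega\in[-1,1]^J$, and all norms and integrals include the expectation. Put $\cN_j=1-\E_j$ and
$$\Pi_D=\prod_{j\in D}\cN_j\prod_{j\notin D}\E_j,\qquad D\subset J.$$
These are mutually orthogonal projections with sum $1$ (the Hoeffding--Efron--Stein decomposition). A function $F$ has \emph{degree} $\le d$ if $\Pi_DF=0$ for $|D|>d$. In that case $\sum_j\|\cN_jF\|^2\le d\|F\|^2$. We call a quantity \emph{small} if it is $O(L^C\eta^c)$ with absolute exponents $C,c>0$.

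\begin{proposition}\label{low}
Let $\Psi(\omega,x)$ have degree $\le\eta^{-3}$ and norm $\le2$. Suppose that $\|\Psi-\tilde\Psi\|+\|H\tilde\Psi\|\le C\eta$ for some $\tilde\Psi$ with values in the domain of $H=H_\omega$. If $a$ is real, $|a|\le1$ and $\|a\|_{\mathrm{Lip}}\le\eta^{-1}$, then $\langle\Op_h(a-\bar a)\Psi,\Psi\rangle$ is small.
\end{proposition}

To prove this, choose $O(r^{-3})$ unit vectors $\rho_\beta$ at distance $\ge\ell$ from the boundary. Choose smooth cutoffs $\chi_\beta\ge0$ supported in $\widehat{B(\rho_\beta,r)}$, with derivatives $O(h^{-|\alpha|/4})$. We arrange that $\chi=\sum\chi_\beta\le1$, with equality where $||\xi|-1|\le h^{1/4}$ and the point lies in the table at distance $\ge2\ell$ from the boundary.

Let $\chi^j$ be the sum of the $\chi_\beta$ over the regular $\rho_\beta$ with marked cell $j$. Put
$$\pi_+=\sum_j\chi^j\E_j,$$
and define $\pi_-$ in the same way with time reversed. These operators satisfy $0\le\pi_\pm\le1$. They commute with each other and with all $\Pi_D$, and they commute with $\cT\cT^*$ up to a negligible error. Moreover,
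\begin{equation}\label{defect}
\langle(1-\pi_+)F,F\rangle=\int\Big(1-\sum_j\chi^j\Big)|F|^2+\sum_j\int\chi^j|\cN_jF|^2 .
\end{equation}

Call a function $F(\omega,x,\xi)$ \emph{stationary} if:
\begin{itemize}
\item it has bounded norm and degree $\le\eta^{-3}$;
\item it is supported in $||\xi|-1|\le h^{2/5}$;
\item $(1-\chi)F$ is small, and $\cU(t)F-F$ is small for $|t|\le1$.
\end{itemize}
Then $\cU(t)F-F$ is also small for $|t|\le CL$. By Lemma \ref{layer} and interior ellipticity, $\cT\Psi$ differs from a stationary function by a small error. So it suffices to show that $\int(a-\bar a)|F|^2$ is small for stationary $F$.

\subsubsection{The part that meets an independent cell}

\begin{lemma}\label{out}
If $F$ is stationary, then so is $F_+=\pi_+F$. Moreover, $(1-\pi_+)F_+$ and $\int(a-\bar a)|F_+|^2$ are small. The same holds for $\pi_-$.
\end{lemma}

\begin{proof}
For any function $g(\rho,\omega)\ge0$, convexity gives
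\begin{equation}\label{fresh}
\int g\,|\pi_+F|^2\le\sum_j\int\chi^j(\E_jg)|\E_jF|^2\le\Big(\max_j\sup_{\operatorname{supp}\chi^j}\E_jg\Big)\|F\|^2 .
\end{equation}
Fix $t\in[\tau,\tau+1]$, and split $F_+=F^{\rm good}+F^{\rm bad}$ according to whether $(\rho,\omega)$ is good. By \eqref{fresh} and Lemma \ref{kick}(1), $\|F^{\rm bad}\|^2\le C\eta^6$. We first show that
\begin{equation}\label{leak}
\|(1-\pi_+)\cU(t)F_+\|\le C\eta,
\end{equation}
by estimating the right side of \eqref{defect} for $\cU(t)F_+$. Its first term is $O(\eta^6)$, by Lemma \ref{prop}(1) and conservation of energy.

For the second term, let $g_j(\rho,\omega)$ be the indicator of the following event. The $\Omega_\omega$-orbit of $\rho$ on $[0,t]$ has clearance $\ge\delta$, does not touch the cell $j$, and ends within $3\delta$ of a regular point with marked cell $j$. Then $g_j$ is independent of $\omega_j$. By \eqref{follow}, $\sum_jg_j\le Cm$.

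By Lemma \ref{prop}(1) and the definition of a good pair, $(\chi^j)^{1/2}\cU(t)(1-g_j)F^{\rm good}$ is negligible. Hence
$$\sum_j\int\chi^j|\cU(t)(1-g_j)F_+|^2\le Cm\eta^6.$$
By Lemma \ref{prop}(2), $\cN_j\cU(t)g_jF_+=\cU(t)g_j\pi_+\cN_jF$ up to a negligible error. Finally, \eqref{fresh} and Lemma \ref{kick}(2) give
$$\sum_j\|g_j\pi_+\cN_jF\|^2\le\eta^6\sum_j\|\cN_jF\|^2\le C\eta^3 .$$
This proves \eqref{leak}.

Now we use stationarity. The function $\cU(0)F_+-F_+$ is small, and $\cU(t)$ is unitary on the range of $\cU(0)$. So, up to small errors,
$$\langle\pi_+F,F\rangle=\langle\cU(t)F_+,\cU(t)F\rangle=\langle\cU(t)F_+,F\rangle=\langle\cU(t)F_+,F_+\rangle,$$
where the last step is \eqref{leak}. On the other hand,
$$|\langle\cU(t)F_+,F_+\rangle|\le\|F_+\|^2\le\langle\pi_+F,F\rangle.$$
So both inequalities are equalities up to small errors. Thus $(1-\pi_+)F_+$ and $\cU(t)F_+-F_+$ are small. This holds for all $t\in[\tau,\tau+1]$, so the group law shows that $F_+$ is stationary.

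Apply Lemma \ref{prop}(1) to the restrictions of $F^{\rm good}$ to the sublevel sets of $\pm a\circ\cF^\tau_\omega$, and integrate over the levels. Up to small errors this gives
$$\int(a-\bar a)|F_+|^2=\int(a-\bar a)|\cU(\tau)F_+|^2=\int(a\circ\cF_\omega^\tau-\bar a)|F_+|^2 .$$
By \eqref{defect}, we may replace $|F_+|^2$ by $\sum_j\chi^j|\E_jF_+|^2$ with a small error. Integrating the $j$-th term first in $\omega_j$ and using Lemma \ref{kick}(3) completes the proof.
\end{proof}

Apply Lemma \ref{out} to $F$, and then its version for $\pi_-$ to $F-F_+$. We obtain
$$F=F_++F_-+F_0,\qquad F_-=\pi_-(1-\pi_+)F,\qquad F_0=(1-\pi_-)(1-\pi_+)F.$$
All three parts are stationary, and $\pi_\pm F_0$ are small. The cross term $\langle(a-\bar a)F_+,F_-\rangle$ is small, because $a$ commutes with $\pi_\pm$ and $(1-\pi_+)F_+$ is small. So Proposition \ref{low} follows once we show that $F_0$ is small.

\subsubsection{The remaining part}\label{trapped}

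Let $\ep>0$ be a small constant. By Lemma \ref{generic}(2), choose $m_0\ge1/\ep$ and $\vt_0$ so that an orbit of length $m_0$ has at most $\ep m_0$ passages with clearance $\le\vt_0$. Choose $\ep_1$ so that orbits starting $10\ep_1$-close stay much closer than $\ep_0$ and $\vt_0^2$ for time $m_0$. Then take $\ep_2$ in (d) sufficiently small in terms of $\ep_1$ and $m_0$.

Partition phase space into pieces of diameter $\le\ep_1$, so that an $\ep_1$-ball meets $O(1)$ of them. The \emph{label} of $\rho_\beta$ consists of its piece and the list of obstacles it hits during $[0,m_0]$. For points of one $\ep_1$-ball, the lists can differ only at the two ends and at passages of small clearance. Hence
\begin{equation}\label{labels}
\text{the points of an $\ep_1$-ball carry at most $e^{C\ep m_0}$ labels,}
\end{equation}
where $C$ is independent of $\ep$.

We first make the propagator exactly local. Let $\omega^\beta$ be obtained from $\omega$ by setting to zero the variables of all cells farther than $\frac32\ell^2$ from the orbit of $\rho_\beta$ on $[0,m_0]$. Put
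$$\cU'=\sum\chi_{\beta'}\,\cU_{\omega^\beta}(m_0)\,\chi_\beta,$$
where the sum is over the pairs with $\rho_{\beta'}$ within a suitable tiny distance of $\cF^{m_0}\rho_\beta$. By Lemma \ref{prop} and \eqref{holder}, $\cU'-\chi\cU(m_0)\chi$ is negligible.

Take $m$ to be a multiple of $10m_0$. Take $T=nm_0$ as in Proposition \ref{disp}, with $T$ a multiple of $m$. Call the multiples of $m/10$ \emph{checkpoints}. Put $Q_i=(\chi-\pi_+)(\chi-\pi_-)$ if $im_0$ is a checkpoint, and $Q_i=1$ otherwise. Let
$$K=(\chi Q_n)\,\cU'\,(\chi Q_{n-1})\,\cU'\cdots\cU'\,(\chi Q_0).$$
Each factor fixes $F_0$ up to a small error and has norm at most $1+O(h^{c_0})$. Therefore
\begin{equation}\label{fix}
\|F_0\|^2=\langle KF_0,F_0\rangle+\text{small}.
\end{equation}

Expand the first and last displayed $\chi$ into the $\chi_\beta$, and expand the other displayed factors $\chi$ according to labels. This gives $K=\sum_{\mathbf w}K_{\mathbf w}$. The term $K_{\mathbf w}$ vanishes unless some chain through points $\rho_\beta$ realizes the word $\mathbf w$. Fix such a chain $\gamma_{\mathbf w}$.

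Any two chains realizing $\mathbf w$ are $\ep_0$-close, hit the same obstacles, and have the same endpoints. By \eqref{maxp}, their directions and collision times differ by tiny amounts. So, without changing $K_{\mathbf w}$, we may keep in the $i$-th cutoff only the $\chi_\beta$ with $\rho_\beta$ at tiny distance from $\gamma_{\mathbf w}(im_0)$.

\emph{Each term is negligible.} By \eqref{follow}, only $O(m)$ marked cells occur in such a neighborhood. So there each $Q_i$ is a signed sum of $O(m^2)$ terms, and each term is a cutoff times at most two operators $\E_j$. Each $\E_j$ is an average of the unitary translations $\omega_j\mapsto\omega_j+s$ modulo $2$.

Replace $\cU'$ by $\chi\cU(m_0)\chi$, and move all translations to one side. What remains, for each $\omega$, is an operator of the form \eqref{word}, up to bounded factors at the two ends. The number of terms is $(Cm)^{CT/m}=h^{-o(1)}$. Proposition \ref{disp} gives
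\begin{equation}\label{each}
\|K_{\mathbf w}\|\le Ch^{c_0},
\end{equation}
with $c_0$ independent of $\ep$.

\emph{Few terms act on each $\Pi_D$.} We claim that, for $|D|\le\eta^{-3}$,
\begin{equation}\label{few}
\#\{\mathbf w:K_{\mathbf w}\Pi_D\ne0\}+\#\{\mathbf w:\Pi_DK_{\mathbf w}\ne0\}\le h^{-o(1)}e^{C\ep T},
\end{equation}
where $C$ is independent of $\ep$. By time reversal, it suffices to treat the first set.

Suppose that at some checkpoint $t\le T-2m$ the chain $\gamma_{\mathbf w}$ satisfies none of (a)--(d). By Lemma \ref{pin}(i), all relevant $\rho_\beta$ at that time are regular. Their marked cells are not in $D$, and the earlier factors $\cU'$ do not depend on the variables of these cells. The operators $\E_j$ preserve independence of a variable. So a function in the range of $\Pi_D$ is still independent of these variables when it reaches the checkpoint, and $\chi-\pi_+$ annihilates it. Hence we need only count words that satisfy one of (a)--(d) at every such checkpoint.

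We specify these words from left to right. The two endpoints, and the labels within time $O(m)$ of either end, allow $h^{-o(1)}$ choices. Suppose the labels are known up to time $t+0.3m$, where $t$ is a checkpoint. We record which of the following two cases occurs.

If (d) holds, the chain stays near one of the finitely many orbits in $Y$. Each label then confines the next point to $O(1)$ balls of radius $\ep_1$. By \eqref{labels}, there are at most $e^{C\ep m}$ continuations up to time $t+0.4m$.

Otherwise, we specify all labels up to time $t+2m$ and an instance of (a), (b) or (c). This allows at most $L^{A_2}$ choices, where $A_2$ depends on $A$ and $\ep$. Two chains with these data are $O(\ell^{1/4})$-close at the flight in question, at equal times, by Lemma \ref{pin}(ii) and \eqref{maxp}. Let $m'=O(\log L)$ be a multiple of $m$ with $L^{A_2}\le e^{\ep m'}$. By \eqref{follow}, the two chains stay $\ep_1$-close up to time $t+2m+m'$. So we advance by more than $m'$, or reach the end of the word, with at most $e^{C\ep m'}$ choices.

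In both cases the number of choices is at most $e^{C\ep}$ per unit time, apart from one incomplete last stage. This proves \eqref{few}.

Let $\Pi^+_{\mathbf w}$ and $\Pi^-_{\mathbf w}$ be the sums of those $\Pi_D$ with $|D|\le\eta^{-3}$ for which $K_{\mathbf w}\Pi_D\ne0$ and $\Pi_DK_{\mathbf w}\ne0$, respectively. By \eqref{each}, \eqref{few} and Cauchy--Schwarz,
$$|\langle KF_0,F_0\rangle|\le Ch^{c_0}\sum_{\mathbf w}\|\Pi^+_{\mathbf w}F_0\|\,\|\Pi^-_{\mathbf w}F_0\|\le h^{c_0-2CC_*\ep-o(1)}\|F_0\|^2.$$
Choose $\ep$ so that the exponent is positive. Then \eqref{fix} shows that $F_0$ is small. This completes the proof of Proposition \ref{low}.\qed

\subsection{Completion of the proof}\label{completion}

Choose a Schwartz function $\Theta$ with Fourier transform supported in $[-1,1]$, such that $\Theta(0)=1$ and $0\le\Theta(x)\le1-c\min(1,x^2)$. Put $V=\Theta(H)$. By Lemma \ref{layer} and interior ellipticity, $\|(1-\chi)\cT V\|\le C\ell^{1/8}$.

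Write $V\cT^*\chi\cT$ as a superposition of the operators $U_\omega(t)\cT^*\chi_\beta\cT$ with $|t|\le1$. By Lemma \ref{prop}(2), each of them depends on only $O(1)$ variables, up to a negligible error. After symmetrizing, we obtain a self-adjoint $V'$ such that
$$\|V-V'\|\le C\ell^{1/8},\qquad\|V'\|_{HS}\le h^{-C}$$
for every $\omega$, and $V'$ raises degrees by at most a constant. For $a$ as in Proposition \ref{low}, put
$$n=\lceil\eta^{-2}\rceil,\qquad\mathcal B=(V')^n\Op_h(a-\bar a)(V')^n.$$

Since $\|HV^n\|\le C\eta$, Proposition \ref{low} applies to $(V')^n\Psi$ whenever $\Psi$ is a unit vector of degree $\le\eta^{-3}/2$. So the compression of the self-adjoint operator $\mathcal B$ to that space has norm at most $\ep_*=CL^C\eta^c$. The operator $\mathcal B$ raises degrees by $O(n)$. Let $p=\lceil L^2\rceil$, so that $pn\ll\eta^{-3}$. Applying $\mathcal B$ repeatedly to the elements of a fixed orthonormal basis of $L^2(\T^2)$, we get
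$$\E\|\mathcal B^p\|_{HS}^2\le\ep_*^{2p-2}\,\E\|\mathcal B\|_{HS}^2\le\ep_*^{2p-2}h^{-C}.$$
By Markov's inequality,
\begin{equation}\label{prob}
\PP(\|\mathcal B\|>2\ep_*)\le4^{-p}h^{-C}=O(h^\infty).
\end{equation}
Every normalized eigenfunction with $|\lambda^2-h^{-2}|\le1$ satisfies $(V')^n\phi_\lambda=\phi_\lambda+O(n\ell^{1/8})$. The Liouville means of $a$ for $\Omega_\omega$ and for $\Omega_*$ differ by $O(\delta)$. So, outside the event in \eqref{prob}, all these eigenfunctions have matrix element within $3\ep_*$ of the mean.

We return to the full series \eqref{model}. Fix $A_0$, and let $h^{-2}$ run through the integers. Let $\mathcal E_h$ be the event that the left side of \eqref{que}, with $\Op_h$, exceeds $L^{-5A_0}$ for some eigenfunction with $|\lambda^2-h^{-2}|\le1$ and some Fourier mode $a$ of frequency $\le L^{A_0}$. Let $\beta_h$ be the conditional probability of $\mathcal E_h$ given all levels other than $k$.

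Almost surely the table satisfies Lemma \ref{generic}. Take it as $\Omega_*$. Varying the level $k$ then produces a family \eqref{family} that contains $\Omega_*$. Choose $A$ large in terms of $A_0$, and apply \eqref{prob} to the real and imaginary parts of the $O(L^{3A_0})$ Fourier modes. It follows that, almost surely, $\beta_h\le h^4$ for all small $h$. On the other hand,
$$\PP(\mathcal E_h\cap\{\beta_h\le h^4\})\le h^4,$$
which is summable. By the Borel--Cantelli lemma, almost surely only finitely many $\mathcal E_h$ occur. Note that no uniformity in $\Omega_*$ was needed.

A Lipschitz function is within $CL^{-A_0}\|a\|_{\mathrm{Lip}}$ of a trigonometric polynomial of degree $L^{A_0}$. This polynomial has $O(L^{3A_0})$ coefficients, each of size $O(\|a\|_\infty)$. Replacing $h$ by $1/\lambda$ changes $\Op_h(a)$ by $O(h^2\|a\|_\infty)$. This proves \eqref{que} with exponent $A_0$. Intersecting over integers $A_0$ and over the two boundary conditions proves Theorem \ref{thm1}.\qed

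\section{Small balls and $L^\infty$ bounds for eigenfunctions}

On a surface with boundary, the general bound $\|\phi_\lambda\|_\infty=O(\lambda^{1/2})$ of \cite{Gr} is attained by the disk. On closed surfaces of negative curvature, B\'erard's work \cite{Be} gains a factor $(\log\lambda)^{-1/2}$. For the tables of Theorem \ref{thm1} one gains every power of the logarithm, up to the boundary.

\begin{theorem}\label{thm2}
Let $\Omega$ be a Sinai table that satisfies the conclusion of Theorem \ref{thm1}, and let $A>0$. For all normalized Dirichlet or Neumann eigenfunctions with $\lambda\geq 2$,
\begin{equation}\label{balls}
\|\phi_\lambda\|^2_{L^2(B(x,\mu)\cap\Omega)}=\frac{|B(x,\mu)\cap\Omega|}{|\Omega|}\Big(1+O\big((\log\lambda)^{-A}\big)\Big),
\end{equation}
uniformly for $x\in\overline\Omega$ and $(\log\lambda)^{-A}\le\mu\le1$. Moreover,
\begin{equation}\label{sup}
\|\phi_\lambda\|_{L^\infty(\Omega)}=O\big(\lambda^{1/2}(\log\lambda)^{-A}\big).
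\end{equation}
\end{theorem}

\begin{proof}
If $a=a(x)$, then $\Op_h(a)$ is multiplication by $a+O(h^{1/2}\|a\|_{\mathrm{Lip}})$. Bound the indicator of $B(x,\mu)$ above and below by functions that pass from $1$ to $0$ over a distance $(\log\lambda)^{-3A}$. Since $|B(x,\mu)\cap\Omega|\ge c\mu^2$, \eqref{que} with exponent $6A$ gives \eqref{balls}.

For \eqref{sup} we use Sogge's localization argument \cite{So}. Take $\Theta$ as in \S\ref{completion} and even, and put
$$\mathcal S=\Theta\big(\mu(\sqrt{-\Delta}-\lambda)\big)+\Theta\big(\mu(\sqrt{-\Delta}+\lambda)\big).$$
By finite speed of propagation, the kernel of $\mathcal S$ is supported within distance $\mu$ of the diagonal. For both boundary conditions, the spectral projection of $\sqrt{-\Delta}$ onto $[\lambda,\lambda+1]$ has norm $O(\lambda^{1/2})$ from $L^2$ to $L^\infty$ \cite{SS}. By orthogonality, $\|\mathcal S\|_{L^2\to L^\infty}\le C(\lambda/\mu)^{1/2}$. Since $\mathcal S\phi_\lambda=(1+\Theta(2\mu\lambda))\phi_\lambda$, we get
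$$|\phi_\lambda(x)|\le C(\lambda/\mu)^{1/2}\|\phi_\lambda\|_{L^2(B(x,\mu)\cap\Omega)}.$$
Take $\mu=(\log\lambda)^{-2A}$, and apply \eqref{balls} with $2A$ in place of $A$.
\end{proof}

\begin{remark}
(a) At the wavelength scale $\mu\sim\lambda^{-1}$, \eqref{sup} improves the bound $O(\mu)$ in \eqref{universal} to $O(\mu(\log\lambda)^{-A})$, at every point of $\overline\Omega$.

(b) No choice of basis is involved in either theorem. Applying \eqref{sup} to the reproducing kernel of an eigenspace shows that the eigenvalue $\lambda^2$ has multiplicity $O(\lambda(\log\lambda)^{-A})$ for every $A$.
\end{remark}

\begin{thebibliography}{CGLQ}
\small
\bibitem[An]{An} N. Anantharaman, \emph{Entropy and the localization of eigenfunctions}, Ann. of Math. 168 (2008).
\bibitem[BDL]{BDL} V. Baladi, M. Demers and C. Liverani, \emph{Exponential decay of correlations for finite horizon Sinai billiard flows}, Invent. Math. 211 (2018).
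\bibitem[BNST]{BNST} P. B\'alint, P. N\'andori, D. Sz\'asz and I. P. T\'oth, \emph{Equidistribution for standard pairs in planar dispersing billiard flows}, Ann. Henri Poincar\'e 19 (2018).
\bibitem[Ba]{Ba} A. Barnett, \emph{Asymptotic rate of quantum ergodicity in chaotic Euclidean billiards}, Comm. Pure Appl. Math. 59 (2006).
\bibitem[Be]{Be} P. B\'erard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. 155 (1977).
\bibitem[BM]{BM} M. Bialy and A. Mironov, \emph{Angular billiard and algebraic Birkhoff conjecture}, Adv. Math. 313 (2017).
\bibitem[CG]{CG} S. Chatterjee and J. Galkowski, \emph{Arbitrarily small perturbations of Dirichlet Laplacians are quantum unique ergodic}, J. Spectr. Theory 8 (2018).
\bibitem[CM]{CM} N. Chernov and R. Markarian, \emph{Chaotic billiards}, Amer. Math. Soc., 2006.
\bibitem[CT]{CT} H. Christianson and J. Toth, \emph{Non-concentration estimates for Laplace eigenfunctions on compact $C^\infty$ manifolds with boundary}, arXiv:2412.17935.
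\bibitem[CGLQ]{CGLQ} K.-M. Chung, S. Guo, Q. Liu and L. Qian, \emph{Tight quantum time-space tradeoffs for function inversion}, FOCS 2020.
\bibitem[DJ]{DJ} S. Dyatlov and L. Jin, \emph{Semiclassical measures on hyperbolic surfaces have full support}, Acta Math. 220 (2018).
\bibitem[GL]{GL} P. G\'erard and \'E. Leichtnam, \emph{Ergodic properties of eigenfunctions for the Dirichlet problem}, Duke Math. J. 71 (1993).
\bibitem[Gr]{Gr} D. Grieser, \emph{Uniform bounds for eigenfunctions of the Laplacian on manifolds with boundary}, Comm. PDE 27 (2002).
\bibitem[Han]{Han} X. Han, \emph{Small scale quantum ergodicity in negatively curved manifolds}, Nonlinearity 28 (2015).
\bibitem[Ha]{Ha} A. Hassell, \emph{Ergodic billiards that are not quantum unique ergodic}, Ann. of Math. 171 (2010).
\bibitem[HR]{HR} H. Hezari and G. Rivi\`ere, \emph{$L^p$ norms, nodal sets, and quantum ergodicity}, Adv. Math. 290 (2016).
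\bibitem[HSY]{HSY} B. Hunt, T. Sauer and J. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).
\bibitem[IV]{IV} M. Ingremeau and M. Vogel, \emph{Improved $L^\infty$ bounds for eigenfunctions under random perturbations in negative curvature}, arXiv:2403.13739.
\bibitem[LZ]{LZ} Z. Li and M. Zworski, \emph{Bouncing-ball modes in ergodic billiards}, arXiv:2609.36501.
\bibitem[Li]{Li} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006).
\bibitem[Mo]{Mo} C. Morawetz, \emph{Decay for solutions of the exterior problem for the wave equation}, Comm. Pure Appl. Math. 28 (1975).
\bibitem[No]{No} S. Nonnenmacher, \emph{Quantum ergodicity and semiclassical measures: mathematical results}, arXiv:2606.12098.
\bibitem[NZ]{NZ} S. Nonnenmacher and M. Zworski, \emph{Quantum decay rates in chaotic scattering}, Acta Math. 203 (2009).
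\bibitem[PS]{PS} V. Petkov and L. Stoyanov, \emph{Geometry of reflecting rays and inverse spectral problems}, Wiley, 1992.
\bibitem[RS]{RS} Z. Rudnick and P. Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. 161 (1994).
\bibitem[SS]{SS} H. Smith and C. Sogge, \emph{On the $L^p$ norm of spectral clusters for compact manifolds with boundary}, Acta Math. 198 (2007).
\bibitem[So]{So} C. Sogge, \emph{Localized $L^p$-estimates of eigenfunctions: a note on an article of Hezari and Rivi\`ere}, Adv. Math. 289 (2016).
\bibitem[ZZ]{ZZ} S. Zelditch and M. Zworski, \emph{Ergodicity of eigenfunctions for ergodic billiards}, Comm. Math. Phys. 175 (1996).
\bibitem[Zh]{Zh} M. Zhandry, \emph{How to record quantum queries, and applications to quantum indifferentiability}, CRYPTO 2019.
\bibitem[Zw]{Zw} M. Zworski, \emph{Semiclassical analysis}, Amer. Math. Soc., 2012.
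\end{thebibliography}

\end{document}
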